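\documentclass[oneside]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{For Which Sparse Graphons is\\ Nontrivial Estimation Possible?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimax bounds describe the hardest graphon in a class. We determine the optimal error for each sparse graphon individually. Let $W$ be a graphon with values at most $\rho=o(1)$. It may vary with the number $n$ of vertices in any way, with no restriction on its number of blocks, rank or smoothness, and the average degree may be anything up to $o(n)$. We show that the information a $W$-random graph carries about its latent labels, and the smallest Kullback--Leibler risk for its edge probabilities, are given uniformly in $W$ by a variational problem about a single vertex. This locates the threshold for nontrivial estimation of the edge probabilities up to a factor $1+o(1)$ in the degree. An estimator that does not know $W$ attains the optimal risk for every graphon with $o(n\sqrt\rho)$ blocks, which is the whole range left open by the lower bound of McMillan and Smith, and for every graphon when the degree is $o(\log n)$. The main step is a decoupling theorem for posterior distributions that does not depend on the dimension of the latent space.
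\end{abstract}

\maketitle

\section{Introduction}

A graphon models a network by giving each vertex a hidden label and joining two vertices with a probability that depends on their labels. Stochastic block models, mixed membership models and random geometric graphs all have this form. In the nonparametric theory the model is allowed to become more complex as the network grows, and the basic question is how much complexity a given number of edges can support.

In the worst case this is well understood. For graphons with $k$ blocks and values at most $\rho$, McMillan and Smith \cite{MS} and Klopp, Tsybakov and Verzelen \cite{KTV} proved that
\begin{equation}\label{MS}
\inf_{\hat W}\sup_W\E\,\delta_2(\hat W,W)=\Omega\Big(\min\Big(\rho,\sqrt{\rho k^2/n^2}\Big)\Big),
\end{equation}
where $\delta_2$ is the $L_2$ distance up to relabeling. So error $o(\rho)$ is out of reach once $k\ge n\sqrt\rho$. It is attainable when $k=o(n\sqrt\rho)$ and $\log k=o(\rho n)$ \cite{KTV}. These bounds do not say what happens for a given graphon. Of two models with the same $k$ and $\rho$, one may be easy to estimate and the other indistinguishable from an Erd\H{o}s--R\'enyi graph.

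In this paper we answer the question graphon by graphon, assuming only that the graph is sparse. Exact formulas for the optimal error go back to the predictions of Decelle et al.\ \cite{DKMZ}. The rigorous versions concern a fixed number of blocks, or special models whose dimension grows slowly (see Section \ref{related}). As far as we know, ours is the first that holds in the nonparametric setting, where the graphon is an arbitrary function of $n$.

\subsection{Graphons and channels}

Let $w:[0,1]^2\to[0,1]$ be symmetric and Borel. We study the graphon $W=\rho w$ and call $d=(n-1)\rho$ the \emph{degree}.

\begin{mydef}[$W$-random graphs and risk]
Draw labels $X=(X_1,\dots,X_n)$ independently from the uniform law $\pi$ on $[0,1]$. The graph $G$ contains each pair $ij$ independently with probability $H_{ij}=W(X_i,X_j)$. The \emph{risk} of an estimator $\hat H=\hat H(G)$ is
$$\cR(\hat H)=\frac1{\rho\binom n2}\sum_{i<j}\E\,\kl(H_{ij},\hat H_{ij}),$$
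where $\kl$ is the Kullback--Leibler divergence between Bernoulli laws.
\end{mydef}

We take $H$ as the target because estimating $W$ itself has no meaningful lower bound at a single graphon: an estimator may simply output $W$. Estimating $H$ is also the usual route to estimating $W$. We write $\|A\|_2^2$ for the average of $A_{ij}^2$ over $i<j$.

Let $\cP$ be the space of probability measures on $[0,1]$. We think of $\mu\in\cP$ as a belief about one label, identify a label with its point mass, and put $w(\mu,\mu')=\iint w\,\dd\mu\,\dd\mu'$.

\begin{mydef}[Channels, fields and stars]
A \emph{channel} is a probability measure on $\cP$ with mean $\pi$. A \emph{field} $h$ is a nonnegative multiple of a channel, and $|h|$ is its mass. The \emph{$h$-star} of a vertex with label $x$ is a Poisson process on $\cP$ with intensity $d\,w(x,\mu)\,h(\dd\mu)$. For a uniform label $X_1$, let $T(h)$ be the distribution of the posterior law of $X_1$ given its $h$-star, and let $J(h)=\frac1dI(X_1;h\text{-star})$.
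\end{mydef}

A channel is the distribution of the posterior in some experiment about a label. We write $\bot$ for the channel that reveals nothing (the point mass at $\pi$) and $\top$ for the channel that reveals the label. For a channel $\nu$, the $\nu$-star is the neighborhood of a vertex when each neighbor is seen through $\nu$. Finally, let $\phi(u)=u\log u$ and define the symmetric bilinear form
$$\Phi(g,h)=\iint\phi(w(\mu,\mu'))\,g(\dd\mu)\,h(\dd\mu'),\qquad \Phi(h)=\Phi(h,h).$$

\begin{mydef}[Optimal channels]
Let
$$\cI(w,d)=\min\big\{J(\nu)+\tfrac12\Phi(\top-\nu)\ :\ \nu\text{ a channel with }T(\nu)=\nu\big\}.$$
A minimizer is called \emph{optimal at degree $d$}. The \emph{error} of a channel is $\cE(\nu)=\Phi(\top)-\Phi(\nu)$.
\end{mydef}

The minimum is attained (Lemma \ref{subgrad}). These quantities depend on $w$ and $d$ but not on $n$.

\subsection{Main result}

\begin{thm}\label{main}
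Let $n\to\infty$ and $\rho\to0$, and let $w=w_n$ be arbitrary. Fix $\epsilon\in(0,1)$ and let $\nu_\pm$ be any optimal channels at degrees $(1\pm\epsilon)d$.
\begin{enumerate}[(a)]
\item The mutual information satisfies $I(X;G)=nd\,\big(\cI(w,d)+o(1)\big)$.
\item With the infimum taken over all estimators, including those that know $W$,
$$\cE(\nu_+)-o(1)\ \le\ \inf_{\hat H}\cR(\hat H)\ \le\ \cE(\nu_-)+o(1).$$
\item Suppose that $d\ge1$, and that either $W$ has at most $k=o(n\sqrt\rho)$ blocks or $d=o(\log n)$. Then an estimator that depends only on $n,\rho,\epsilon$, and on $k$ in the first case, has risk at most $\cE(\nu_-)+o(1)$.
\end{enumerate}
\end{thm}

Since the sequence $w_n$ is arbitrary, the $o(1)$ terms are uniform over all graphons, and this uniformity is the substance of the theorem. The error of an optimal channel is nonincreasing in the degree, and the slack $\epsilon$ allows for its jumps.

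Neither $o(\cdot)$ in the hypothesis of (c) can be replaced by $O(\cdot)$. A graphon with $k$ blocks has $I(X;G)\le n\log k$, so its optimal channels satisfy $\cE(\nu)\le2\cI(w,d)\le2(\log k)/d$; the first inequality is \eqref{sub} below with $t'=0$. For $k=\lceil n\sqrt\rho\rceil$ and $d=C\log n$ with $C$ large, the conclusion of (c) would therefore contradict \eqref{MS}. Thus the barrier found by McMillan and Smith is the point at which not knowing the graphon can begin to cost anything.

The theorem also settles when nontrivial estimation is possible in $L_2$. This can mean beating the best constant estimator, whose squared error is $V=\operatorname{Var}(H_{12})$, or it can mean reaching error $o(\rho)$.

\begin{cor}\label{L2}
In the setting of Theorem \ref{main}:
\begin{enumerate}[(a)]
\item If $\Phi(\nu_+)-\Phi(\bot)\to0$, every estimator has $\E\|\hat H-H\|_2^2\ge V-o(\rho^2)$. If $\Phi(\nu_-)-\Phi(\bot)=\Omega(1)$, some estimator has $\E\|\hat H-H\|_2^2\le V-\Omega(\rho^2)$.
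\item If $\cE(\nu_+)=\Omega(1)$, every estimator has $\E\|\hat H-H\|_2^2=\Omega(\rho^2)$. If $\cE(\nu_-)\to0$, some estimator has $\E\|\hat H-H\|_2^2=o(\rho^2)$.
\end{enumerate}
Under the hypothesis of Theorem \ref{main}(c), its estimator achieves both upper bounds. If $W$ has $o(n\sqrt\rho)$ blocks and $\cE(\nu_-)\to0$, it also estimates $W$ with $\delta_2$ error $o(\rho)$.
\end{cor}

The variational problem can be solved in models of growing dimension. Any standard probability space can serve as the label space, and in the Appendix we work out the following example.

\begin{prop}\label{geo}
Let the labels be standard Gaussian vectors in $\mathbb R^D$ and let $w(x,y)=\kappa(x\cdot y/\sqrt D)$, where $\kappa:\mathbb R\to[0,1]$ is a fixed Borel function, not almost everywhere constant. Suppose that $\rho\to0$, $D\to\infty$ and $d/D\to\alpha\in(0,\infty)$. With $z,z'$ independent standard normals, put $\gamma(s)=\E_z\,\phi\big(\E_{z'}\kappa(\sqrt s\,z+\sqrt{1-s}\,z')\big)$. Then
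$$\frac{I(X;G)}{nd}\to\min_{0\le p<1}\Big\{\frac{\gamma(1)-\gamma(p^2)}2-\frac{p+\log(1-p)}{2\alpha}\Big\}.$$
The constant estimator can be beaten by $\Omega(\rho^2)$ if $\alpha>\alpha_c$ and cannot if $\alpha<\alpha_c$, where
$$\alpha_c=\inf_{0<p<1}\frac{-p-\log(1-p)}{\gamma(p^2)-\gamma(0)}.$$
\end{prop}

Our results do not cover constant $\rho$, and our estimators are not computationally efficient. As in \cite{MS}, errors are measured on the scale of the upper bound $\rho$.

\subsection{Techniques: decoupling without dimension}

Proofs of formulas of this kind need the posteriors at two vertices to behave like independent draws from one deterministic channel. The standard argument perturbs the model separately in each direction of the latent space, so its error grows with the dimension. Our main technical contribution, Proposition \ref{decouple}, removes the dimension altogether. It rests on the fact that the graph holds only $O(d)=o(n)$ nats about any one label.

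The proof resamples the vertices in $M$ groups, in the manner of the Efron--Stein inequality. The effect of one group on the other posteriors is at most the effect of revealing its labels. We show that this is in turn equivalent to adding a deterministic field of mass $O(1/M)$. The form $\Phi$ need not be positive semidefinite, but it is supermodular for the order that compares channels by informativeness. This allows the bounds at the two vertices to be multiplied. Each group then contributes $O(1/M^2)$, and the total vanishes.

Given decoupling, we replace the edges by stars a little at a time. Doing so for two graphs at once shows that the information per edge is nearly the same on $n$ vertices as on any larger number $N$, at equal $w$ and $d$. We can then send $N\to\infty$ with $w$ and $d$ frozen, where compactness is available.

\subsection{Related work}\label{related}

Minimax rates for $H$ are due to Gao, Lu and Zhou \cite{GLZ} for dense graphs and to \cite{KTV} for sparse graphs. Rates in $\delta_2$ appear in \cite{KTV,MS}.

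For a fixed block model at fixed degree, Theorem \ref{main}(a) is a form of the prediction of \cite{DKMZ}. Coja-Oghlan et al.\ \cite{CKPZ} proved a formula under a convexity condition, and Yu and Polyanskiy \cite{YP} treated two symmetric communities. Dominguez and Mourrat \cite{DM1,DM2} developed the interpolating model that we use. For two communities they showed that the limit, if it exists, is the value at some fixed point of $T$. They also showed that the fixed point constraint cannot in general be dropped. The case of fixed $w$ and $d$ is one step of our argument (Proposition \ref{fixed}), and we include a proof. By itself it says nothing when $w$ or $d$ changes with $n$.

For fixed rank, large degree and weak signal, see \cite{DAM,LM,CMX}. With Gaussian noise, formulas are available for rank $o(n^{1/20})$ \cite{Reeves} and, in scalar form, for rank $o(\sqrt{\log n})$ \cite{BKR}. The order of the recovery threshold in geometric graphs related to those of Proposition \ref{geo} is studied in \cite{MZ,MWX,FZ}.

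We borrow several tools. Conditioning on a few samples to remove correlations is the pinning method \cite{Mon,CKPZ}. Lemma \ref{small}(a) is a version of the Poisson derivative formula \cite{GSV}, and Lemma \ref{gen} is an information-theoretic generalization bound in the style of \cite{XR}. Section \ref{compare} is a discrete version of adaptive interpolation \cite{BM} and of Mourrat's uniqueness argument \cite{Mou}. The monotone iteration in Lemma \ref{subgrad} has a precedent in coding theory \cite{KYMP}, and the mixture estimator follows Yang and Barron \cite{YB}.

\section{Decoupling the Posteriors}\label{sec2}

Throughout, $n\to\infty$, $\rho\to0$, and all other objects may depend on $n$ unless they are called fixed. In particular $(d+1)/n\to0$. The symbol $\omega$ denotes a bounded concave nondecreasing function with $\omega(0+)=0$. It may change from line to line but does not depend on $n$. On $[0,1]$ we have $-1\le\phi\le0$, $\phi''\ge1$ and $|\phi(u)-\phi(u')|\le\omega(|u-u'|)$.

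An observation is \emph{fresh} if it is generated from its parameters with new randomness. A fresh Poisson process whose intensity is bounded by a known measure of mass $\lambda$ carries at most $\lambda$ nats, whatever else is observed, since its divergence from the process with that measure is at most $\lambda$.

\subsection{The interpolating model}

For probability measures on $\cP$, write $\alpha\preceq\alpha'$ if there is a coupling $(\mu,\mu')$ of them with $\E[\mu'\mid\mu]=\mu$. By Strassen's theorem \cite{Str} this holds exactly when $\int f\,\dd\alpha\le\int f\,\dd\alpha'$ for all continuous convex $f$. Every channel lies between $\bot$ and $\top$. For fields, write $g\preceq h$ if $|g|\le|h|$ and $g+(|h|-|g|)\bot\preceq h$ after normalization. This relation depends only on $h-g$ and is preserved by sums. If $g\preceq h$, a $g$-star can be simulated from an $h$-star by moving each point backwards along the coupling and then thinning.

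\begin{lem}\label{super}
If $\alpha\preceq\alpha'$ and $\beta\preceq\beta'$ are probability measures on $\cP$, then $\Phi(\alpha'-\alpha,\beta)\ge0$ and $\Phi(\alpha'-\alpha,\beta'-\beta)\ge0$.
\end{lem}

\begin{proof}
Take independent couplings $(\mu,\mu')$ and $(\lambda,\lambda')$, condition on $\mu$ and $\lambda$, and put $\xi=w(\mu',\lambda')$. The first claim is Jensen's inequality. The second follows from
$$\E\phi(\xi)-\E\phi(\E[\xi\mid\mu'])-\E\phi(\E[\xi\mid\lambda'])+\phi(\E\xi)\ge0.$$
Indeed, the left side is $\E\xi$ times the mutual information of $\mu'$ and $\lambda'$ under the law tilted by $\xi$.
\end{proof}

\begin{lem}\label{small}
Let $\cG$ be a random variable and let $\lambda\le1/2$.
\begin{enumerate}[(a)]
\item Let $\zeta$ be a probability measure determined by $\cG$, and $\xi$ a $[0,1]$-valued function determined by $X$. A fresh Poisson process $N$ with intensity $\lambda\xi\zeta$ satisfies
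$$I(X;N\mid\cG)=\lambda\,\E\int\big[\phi(\xi)-\phi(\E[\xi\mid\cG])\big]\dd\zeta+O(\lambda^2).$$
For scalar $\xi$ the same holds for a fresh Bernoulli$(\lambda\xi)$ variable.
\item Let $\xi$ be scalar and let $N$ be Poisson$(\lambda\xi)$ given $X$, but not necessarily fresh. For every $\delta>0$ the same formula holds with an additional error of at most $\delta\lambda+C_\delta I(N;\cG\mid X)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Under $\E_0$ let $N$ have intensity $\lambda\zeta$, and let $\Lambda\le\exp(\lambda)$ be the likelihood ratio. The information is $\E_0[\phi(\Lambda)-\phi(\E_0[\Lambda\mid\cG,N])]$. Two or more points occur with probability $O(\lambda^2)$. With no points, $\Lambda=1+O(\lambda)$ and the Jensen gap is $O(\lambda^2)$. With one point, $\Lambda$ is $1+O(\lambda)$ times the value of $\xi$ there, which gives the main term. The Bernoulli case is identical.

(b) Let $\iota=I(N;\cG\mid X)$ and let $N'$ be a fresh copy of $N$. Then
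$$I(X;N\mid\cG)-I(X;N'\mid\cG)=\iota-I(\cG;N)+I(\cG;N')=\iota-\E_0[\psi(p)-\psi(p')],$$
where $\psi(u)=\phi(u)-u+1$, and $p$ and $p'\le2$ are the densities of $(\cG,N)$ and $(\cG,N')$ under $\E_0$. Put $\beta=p\log(p/p')-p+p'\ge0$. Data processing gives $\E_0\beta\le\iota$. Where the count is zero, $p'=1+O(\lambda)$ and $\psi(p)-\psi(p')=\beta+(p-p')\log p'$. By Pinsker's inequality this part contributes $O(\iota+\lambda\sqrt\iota)=O(\iota+\lambda^2)$. The remaining event has probability at most $\lambda$. There we use $|\psi(p)-\psi(p')|\le\delta+C_\delta\beta$, which holds by uniform continuity for $p\le10$ and because $\beta=\Omega(p\log p)$ for $p>10$.
\end{proof}

For $t\in[0,1]$ and a field $h$, the \emph{model $(t,h)$} has an observation $\cO$ consisting of a count $A_{ij}\sim\text{Poisson}(t\rho\,w(X_i,X_j))$ for each pair and an $h$-star at each vertex, all independent given $X$. Let $\nu_n(t,h)$ be the distribution of the posterior law of $X_1$, and put
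$$\Pi_n(t,h)=\E\phi\big(\E[w(X_1,X_2)\mid\cO]\big),\qquad F_n(t,h)=\tfrac t2\Phi(\top)+\Phi(h,\top)-\frac{I(X;\cO)}{nd}.$$
Both $\nu_n$ and $\Pi_n$ are increasing in $t$ and $h$. Lemma \ref{small}(a) with $\lambda\to0$ shows that along any segment of parameters, with $g$ a difference of fields,
\begin{equation}\label{deriv}
\partial_tF_n=\tfrac12\Pi_n,\qquad \partial_gF_n=\Phi(g,\nu_n).
\end{equation}
At $t=0$ we have $\nu_n(0,h)=T(h)$ and $F_n(0,h)=\Psi(h)$, where $\Psi(h)=\Phi(h,\top)-J(h)$. The rest of this section proves the following.

\begin{prop}[Decoupling]\label{decouple}
If $|h|=O(1)$ and $\sigma>0$ is fixed, then
$$\int_0^\sigma\big|\Pi_n(t,h+s\top)-\Phi(\nu_n(t,h+s\top))\big|\,\dd s\to0.$$
\end{prop}

\subsection{Small amounts of information}

A belief that holds $o(m)$ nats cannot be tailored to $m$ independent labels.

\begin{lem}\label{gen}
Let $x_1,\dots,x_m$ be independent uniform labels. Let $\mu,\mu'$ be random elements of $\cP$, depending on them in any way, with $\E\KL(\mu\|\pi)\le K$ and $\E\KL(\mu'\|\pi)\le K$. For a fixed continuous $\psi$ on $[0,1]^2$,
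$$\Big|\frac1m\sum_i\E\psi\big(w(\mu,x_i),w(\mu',x_i)\big)-\E\int\psi\big(w(\mu,z),w(\mu',z)\big)\dd z\Big|\le\omega(K/m).$$
\end{lem}

\begin{proof}
Let $Z$ consist of $r$ fresh samples from each of $\mu$ and $\mu'$. Replacing $\mu,\mu'$ by the empirical measures changes each term by at most $\omega(1/r)$. Since the $x_i$ are independent, $\sum_iI(Z;x_i)\le I(Z;\mu,\mu')\le2rK$. On average over $i$, the pair $(Z,x_i)$ is therefore within total variation $\sqrt{rK/m}$ of an independent pair. Take $r=\lceil\sqrt{m/K}\rceil$.
\end{proof}

When $\E[\mu'\mid\mu]=\mu$, define the \emph{gap} of $(\mu,\mu')$ to be $\Delta=\E\int[\phi(w(\mu',z))-\phi(w(\mu,z))]\dd z\ge0$.

\begin{lem}\label{gap}
Let $(\mu,\mu')$ have gap $\Delta$, with $\E\KL(\mu'\|\pi)=O(d)$. Consider the posterior law of a vector of $\Theta(n)$ independent uniform labels given any random variable. Let $\lambda$ be its marginal at a uniform coordinate, chosen independently of everything else. Then $\E|w(\mu',\lambda)-w(\mu,\lambda)|\le\sqrt{2\Delta}+o(1)$.
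\end{lem}

\begin{proof}
Draw a vector $(x_i)$ from the posterior. Unconditionally its entries are independent and uniform. By Jensen's inequality the left side is at most the average of $\E|w(\mu',x_i)-w(\mu,x_i)|$. By Lemma \ref{gen} this is $\E\int|w(\mu',z)-w(\mu,z)|\dd z+o(1)$. Now use $\phi''\ge1$.
\end{proof}

To bound gaps, let $Y_s$ denote fresh $s\top$-stars at all vertices, and let $\cV,U$ be any random variables. Let $\Delta_v(s)$ be the gap between the posteriors of $X_v$ given $(\cV,Y_s)$ and given $(\cV,U,Y_s)$. By Lemma \ref{small}(a),
\begin{equation}\label{gapsum}
d\sum_v\int_0^\sigma\Delta_v(s)\,\dd s=I(X;Y_\sigma\mid\cV)-I(X;Y_\sigma\mid\cV,U)=I(U;Y_\sigma\mid\cV)\le I(U;X\mid\cV).
\end{equation}

We will compare posteriors in several dependent copies of the model. Fix $\eta\in(0,1)$.

\begin{mydef}[Views]
A \emph{view} $a$ consists of a vector $X^a$ of $\Theta(n)$ independent uniform labels, a random variable $\cV^a$ with $I(X^a;\cV^a)=O(nd)$, and an offset $c\in[0,1]$, which is zero unless stated. To \emph{draw} from $a$, pick a uniform coordinate $v$ and a uniform $s\in[c,c+\eta]$, and output the posterior law of $X^a_v$ given $\cV^a$ and fresh $s\top$-stars at all coordinates. For views on a common probability space, put
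$$\br{a,b}=\E\phi(w(\mu_a,\mu_b)),$$
where the draws $\mu_a,\mu_b$ are made with separate randomness. Extend the bracket bilinearly.
\end{mydef}

Since the labels are independent, every draw satisfies $\E\KL(\mu_a\|\pi)=O(d)$. Write $a^U$ for the view $a$ with $U$ added to its observation. Lemma \ref{gap} and \eqref{gapsum} give, for $u\le1$,
\begin{equation}\label{stable}
I(U;X^a\mid\cV^a)\le und\quad\Longrightarrow\quad|\br{a^U-a,b}|\le\omega(u)+o(1).
\end{equation}
Write $a\le a'$ if the two views have the same labels and offset and $\cV^a$ is a function of $\cV^{a'}$.

\begin{lem}\label{indep}
Consider a fixed number of views, all determined by a random variable $\Xi$. There is a random variable $U$ with $I(U;\Xi)=o(nd)$ such that any two of them satisfy
$$\br{a,b}=\br{a^U,b^{*U}}+o(1)=\E\,\Phi(\nu_a^U,\nu_b^U)+o(1).$$
Here $b^*$ is the view $b$ in a copy of $\Xi$ resampled given $U$, and $\nu_a^U$ is the conditional law given $U$ of a draw from $a^U$. In particular, if $a\le a'$ and $b\le b'$ then
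\begin{equation}\label{supview}
\br{a'-a,b}\ge-o(1),\qquad\br{a'-a,b'-b}\ge-o(1).
\end{equation}
\end{lem}

\begin{proof}
Put $r=\lceil(n/(d+1))^{1/4}\rceil$ and $K=\lceil\sqrt{n(d+1)}\rceil$. Form $Z$ by making one draw from each view and taking $r$ samples from each draw. Then $I(Z;\Xi)=O(rd)$. Let $Z,Z',Z_1,Z_2,\dots$ be independent repetitions given $\Xi$. By exchangeability and the chain rule,
$$\sum_{m<K}I(Z;Z'\mid Z_1,\dots,Z_m)=I(Z;Z_1,\dots,Z_K)=O(rd).$$
So $U=(Z_1,\dots,Z_m)$ satisfies $I(Z;Z'\mid U)=O(rd/K)=o(1)$ for some $m<K$. Also $I(U;\Xi)=O(Krd)=o(nd)$. Since $r\to\infty$, the pair $(Z,Z')$ determines $w(\mu_a,\mu_b)$ up to a mean error $o(1)$. Pinsker's inequality now gives $\br{a,b}=\br{a,b^*}+o(1)$, and two applications of \eqref{stable} add $U$ to both views. Draws from $a^U$ and $b^{*U}$ are independent given $U$, which gives the second equality. Finally $a\le a'$ implies $\nu_a^U\preceq\nu_{a'}^U$, so \eqref{supview} follows from Lemma \ref{super}.
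\end{proof}

\subsection{The effect of a group of vertices}

Let $R=(X,\cO)$ be a copy of the model $(t,h)$ with $|h|=O(1)$, regarded as a view. Let $S$ be a set of vertices with $\Omega(n)\le|S|\le n/2$. Write $X'$ for the labels outside $S$ and $\cO'$ for the observations that do not involve $S$. We use four views with labels $X'$:
$$a_0=(X',\cO'),\qquad a_1=(X',\cO),\qquad a_2=(X',(\cO,X_S)),$$
and $a_3$, which is $a_0$ with offset $c=t|S|/(n-1)$. Note that $a_0\le a_1\le a_2$. The next lemma says that a revealed group acts like the deterministic field $c\top$, even when tested against a view that depends on that group.

\begin{lem}\label{group}
For every view $b$ on the same probability space, $\br{a_2-a_3,b}\to0$.
\end{lem}

\begin{proof}
Let $A$ denote the counts between $S$ and its complement. Draws from $a_2$ are unchanged if we reduce its observation to $(\cO',X_S,A)$, and draws from $a_3$ are unchanged if we add $X_S$. Make these changes and apply Lemma \ref{indep} to $a_2,a_3,b$. Put $\zeta=\nu_b^U$, and let $Z_u$ be fresh $u\zeta$-stars at the vertices outside $S$. (Stars make sense for any finite measure on $\cP$.)

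For $i=2,3$, consider the information about $X'$ contained in $\cV^{a_i}$, $U$, $Z_u$ and the stars used in a draw from $a_i$. Let $\Gamma_i(u)$ be its average over $s$, divided by $(n-|S|)d$. By Lemma \ref{small}(a),
$$\Gamma_3'(u)-\Gamma_2'(u)=\br{a_2^{U,Z_u}-a_3^{U,Z_u},\,b^{*U}}.$$
By \eqref{stable} and Lemma \ref{indep}, this is within $\omega(u)+o(1)$ of $\br{a_2-a_3,b}$. Integrating over a short interval of $u$, we see that it suffices to prove $\Gamma_2(u)-\Gamma_3(u)\to0$ for each fixed $u\in[0,1]$. With $\cG=(\cO',X_S,U,Z_u,Y_s)$, and with $Y'$ fresh $c\top$-stars outside $S$, it is enough to show that uniformly in $s\le\eta$,
\begin{equation}\label{swap}
I(X;A\mid\cG)-I(X;Y'\mid\cG)=o(nd).
\end{equation}

We exchange $A$ for $Y'$ one pair at a time. Split the star of $Y'$ at $v$ into independent stars $Y'_e$ of intensity $t\rho\,w(X_v,z)\dd z$, one for each pair $e=(v,i)$ with $i\in S$. Order the pairs first by $v$ and then by a uniformly random ordering of $S$. Put $\cG_e=(\cG,A_{<e},Y'_{>e})$, and let $\mu_e$ be the law of $X_v$ given $\cG_e$. For each ordering, the left side of \eqref{swap} equals $\sum_e[I(X;A_e\mid\cG_e)-I(X;Y'_e\mid\cG_e)]$. The counts $A_e$ are not fresh, because $U$ depends on them. However, the chain rule gives
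$$\sum_eI(A_e;\cG_e\mid X)=I(A;\cG\mid X)=I(A;U\mid X,\cO')\le I(U;\Xi)=o(nd).$$
Apply both parts of Lemma \ref{small} and let $\delta\to0$ slowly. Since $n^2\rho^2=o(nd)$, the left side of \eqref{swap} is
$$t\rho\sum_{e=(v,i)}\E\Big[\int\phi(w(\mu_e,z))\dd z-\phi(w(\mu_e,X_i))\Big]+o(nd).$$
Now average over the ordering. Given the set of elements of $S$ that precede $i$, the index $i$ is uniform among the $m$ remaining elements, and $\mu_e$ does not depend on which of them it is. Lemma \ref{gen} bounds the corresponding term by $\omega(I_v/m)$, where $I_v=I(X_v;\cG,A,Y')$. We have $\sum_vI_v\le I(X';\cG,A,Y')=O(nd)$, and $m$ runs over $1,\dots,|S|$. As $\omega$ is bounded and concave and $d=o(|S|)$, the average of these bounds tends to zero.
\end{proof}

\begin{lem}\label{selfavg}
Let $\bar\nu=\frac1\eta\int_0^\eta\nu_n(t,h+s\top)\dd s$. Then $\br{R,R}=\Phi(\bar\nu)+o(1)$.
\end{lem}

\begin{proof}
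Fix $M\ge4$, split the vertices into nearly equal groups $S_1,\dots,S_M$, and put $\beta=4/(M\eta)$. Let $S$ be one of the groups. Let $R'$ be a second copy of the model, coupled to $R$ in any way, with associated views $b_0,\dots,b_3$. We claim that
\begin{equation}\label{square}
|\br{R-a_0,R'-b_0}|\le4\beta^2+o(1).
\end{equation}
The views $a_3$ and $a_0$ differ only in the law of $s$, and the two densities are at $L_1$ distance at most $2c/\eta\le\beta$. So $|\br{a_3-a_0,b}|\le\beta$ for every view $b$, and $|\br{a_3-a_0,b_3-b_0}|\le\beta^2$. By \eqref{supview} and Lemma \ref{group}, the following hold up to $o(1)$:
\begin{gather*}
0\le\br{a_1-a_0,b}\le\br{a_2-a_0,b}=\br{a_3-a_0,b}\le\beta,\\
0\le\br{a_1-a_0,b_1-b_0}\le\br{a_2-a_0,b_2-b_0}=\br{a_3-a_0,b_3-b_0}\le\beta^2.
\end{gather*}
Inside a bracket, $R-a_0=(a_1-a_0)+\theta(a_S-a_1)$, where $a_S=(X_S,\cO)$ and $\theta=|S|/n\le\beta/2$. The same holds for $R'$, and expanding gives \eqref{square}.

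Generate $R$ from independent variables $\chi_1,\dots,\chi_M$. Here $\chi_j$ holds the labels and stars of $S_j$, and the uniform seeds for the counts joining $S_j$ to $S_1\cup\dots\cup S_j$. Let $R_j$ be generated from $\chi_1,\dots,\chi_j$ and independent copies $\chi'_{j+1},\dots,\chi'_M$. Then $R_M=R$ and $\br{R,R_0}=\Phi(\bar\nu)$. Take $S=S_j$. The view $a_0$ uses neither $\chi_j$ nor $\chi_j'$, so exchanging these shows that $\br{a_0,R_j-R_{j-1}}=0$. Moreover $R_j$ and $R_{j-1}$ have the same view $b_0$. Hence
$$\br{R,R_j-R_{j-1}}=\br{R-a_0,R_j-b_0}-\br{R-a_0,R_{j-1}-b_0}.$$
Summing over $j$ and using \eqref{square}, we get $|\br{R,R}-\Phi(\bar\nu)|\le128/(M\eta^2)+o(1)$. Let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decouple}]
Let $\cO_s=(\cO,Y_s)$ and let $\mu_v$ be the law of $X_v$ given $\cO_s$. We first show that
\begin{equation}\label{thermal}
\int_0^\sigma\E\big|\E[w(X_1,X_2)\mid\cO_s]-w(\mu_1,\mu_2)\big|\,\dd s\to0.
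\end{equation}
Let $K=\lceil\sqrt{n(d+1)}\rceil$ and $B_m=\{3,\dots,m+2\}$. By exchangeability and the independence of the labels,
$$\sum_{m<K}I(X_1;X_2\mid\cO_s,X_{B_m})=I(X_1;X_{B_K}\mid\cO_s)\le I(X_1;\cO_s\mid X_2,\dots,X_n)=O(d).$$
So some $B=B_m$ has $\int_0^\sigma I(X_1;X_2\mid\cO_s,X_B)\dd s\to0$. Let $\mu'_v$ be the law of $X_v$ given $(\cO_s,X_B)$. By Pinsker's inequality, $\E[w(X_1,X_2)\mid\cO_s,X_B]-w(\mu_1',\mu_2')$ tends to zero in $L_1$, on average over $s$. Next,
$$I(X_B;Y_\sigma\mid\cO)\le I(X_B;\cO_\sigma\mid X_{B^c})=O(Kd)=o(nd).$$
By \eqref{gapsum}, the gap of $(\mu_v,\mu_v')$ tends to zero on average over $s$ and $v\notin B$. Apply Lemma \ref{gap} to each of two independent uniform vertices outside $B$. By exchangeability, this lets us replace $w(\mu_1',\mu_2')$ by $w(\mu_1,\mu_2)$. Taking the conditional expectation given $\cO_s$ proves \eqref{thermal}.

Now put $\nu_s=\nu_n(t,h+s\top)$ and $\Delta(s)=\Phi(\top,\nu_{s+\eta}-\nu_s)$, and let $R=(X,\cO_s)$. Two applications of Lemma \ref{gap} give $|\E\phi(w(\mu_1,\mu_2))-\br{R,R}|\le\omega(\Delta(s))+o(1)$. Lemmas \ref{selfavg} and \ref{super} give $|\br{R,R}-\Phi(\nu_s)|\le2\Delta(s)+o(1)$. Since $\int_0^\sigma\Delta\le\eta$, the integral in the proposition is at most $\omega(\eta)+o(1)$, where this $\omega$ does not depend on $\eta$. Let $\eta\to0$.
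\end{proof}

\section{Proof of Main Theorem}

We first show that $F_n$ hardly depends on $n$. We then identify its value and deduce the statements about estimators.

\subsection{The number of vertices does not matter}\label{compare}

Fix a convex cone of fields containing $\top$. Outside the Appendix it is the cone of all fields. A \emph{solution} is a sequence of pairs $(F,\nu)$ of functions of $t\in[0,1]$ and $h$ in the cone, such that $\nu$ is increasing, its values are channels in the cone, and
\begin{gather}
\Phi(g,\nu(t,h))\le F(t,h+g)-F(t,h)\le\Phi(g,\nu(t,h+g)),\label{S1}\\
\tfrac\tau2\Phi(\nu(t-\tau,h))-o(1)\le F(t,h)-F(t-\tau,h)\le\tfrac\tau2\Phi(\nu(t,h+\tau\top))+o(1).\label{S2}
\end{gather}
We require \eqref{S1} for all $g$ in the cone, and \eqref{S2} for each fixed $\tau>0$, uniformly over $t\ge\tau$ and bounded $|h|$.

The pair $(F_n,\nu_n)$ is a solution. Indeed, \eqref{deriv} and monotonicity give \eqref{S1}. They also give, for any $\sigma>0$,
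$$\tfrac\tau2\Pi_n(t-\tau,h+\sigma\top)-\sigma\le F_n(t,h)-F_n(t-\tau,h)\le\tfrac\tau2\Pi_n(t,h).$$
Proposition \ref{decouple} and monotonicity turn this into \eqref{S2} as $\sigma\to0$. The same is true of $(F_N,\nu_N)$ for any $N=N(n)\ge n$. Here the model on $N$ vertices has the same $w$ and $d$, with $d/(N-1)$ in place of $\rho$.

Fix an integer $K$, and put $m=K^2$, $\tau=1/m$ and $t_j=1-j\tau$. A \emph{ladder} is an array of fields $h_j^\ell$ of bounded mass in the cone, for $0\le j\le m$ and $0\le\ell\le K+1$, such that
$$h_{j+1}^\ell=h_j^\ell+\tau\zeta_j^\ell\quad\text{for channels $\zeta_j^\ell$ in the cone},\qquad h_j^{\ell+1}\succeq h_j^\ell+\tau\top.$$
Any increasing channel-valued rule $\zeta(t,h)$ generates a ladder from a field $h_0$: start from $h_0^\ell=h_0+\ell\tau\top$ and use $\zeta_j^\ell=\zeta(t_j,h_j^\ell)$.

\begin{lem}\label{ladder}
For any solution and any ladder, with $\nu_j^\ell=\nu(t_j,h_j^\ell)$,
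$$\frac1K\sum_{\ell=1}^K\sum_{j<m}\Big|F(t_{j+1},h_{j+1}^\ell)-F(t_j,h_j^\ell)-\tau\Phi(\zeta_j^\ell,\nu_j^\ell)+\tfrac\tau2\Phi(\nu_j^\ell)\Big|\le\frac6K+o(1).$$
\end{lem}

\begin{proof}
Make each step by first lowering $t$ and then adding the field. Since $h_{j+1}^{\ell-1}\preceq h_j^\ell$, all values of $\nu$ that appear in \eqref{S1} and \eqref{S2} lie between $\nu_{j+1}^{\ell-1}$ and $\nu_j^{\ell+1}$, as does $\nu_j^\ell$. Put $q_j^\ell=\Phi(\top,\nu_j^\ell)\in[-1,0]$. By Lemma \ref{super}, each summand is at most $2\tau(q_j^{\ell+1}-q_{j+1}^{\ell-1})+o(1)$. These differences telescope in $\ell$ and in $j$, and their sum is at most $2m+K$.
\end{proof}

\begin{prop}\label{unique}
Suppose that two solutions $(F,\nu)$ and $(F',\nu')$ satisfy $F(0,h)-F'(0,h)\to0$ uniformly for bounded $|h|$. Then $F(1,h_0)-F'(1,h_0)\to0$ whenever $|h_0|=O(1)$. In particular $\sup_{N\ge n}|F_n(1,h_0)-F_N(1,h_0)|\to0$.
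\end{prop}

\begin{proof}
Use the ladder generated by $\zeta=(\nu+\nu')/2$. Then $\Phi(\zeta,\nu)-\frac12\Phi(\nu)=\frac12\Phi(\nu,\nu')$, which is symmetric in the two solutions. By Lemma \ref{ladder}, for some $\ell\le K$ the difference $F-F'$ changes by at most $12/K+o(1)$ between $(1,h_0^\ell)$ and $(0,h_m^\ell)$. Replacing $h_0^\ell$ by $h_0$ costs at most $2/K$. Let $K\to\infty$.
\end{proof}

\subsection{The value of the limit}

In this subsection $w$ and $d$ are fixed. Fields of bounded mass form a compact metrizable set in the weak topology.

\begin{lem}\label{cont}
The maps $\Phi$, $T$, $\Psi$ and $F_N$ are continuous. If $|h|=|h'|$ and $\Phi(h,\zeta)=\Phi(h',\zeta)$ for all channels $\zeta$, then $\Psi(h)=\Psi(h')$ and $T(h)=T(h')$.
\end{lem}

\begin{proof}
For continuous positive $w$, continuity of $\Phi$ is clear, and that of $T$ follows from Bayes' formula by conditioning on the size of the star. Replacing $w$ by $w'$ changes $\Phi$ on channels by at most $\omega(\|w-w'\|_1)$. It changes the joint law of a label and its $h$-star by at most $d|h|\|w-w'\|_1$ in total variation. So for general $w$, both maps are uniform limits of continuous maps. By \eqref{deriv}, $|F_N(t,h)-F_N(t,h')|\le\sup_\zeta|\Phi(h-h',\zeta)|$, which gives the claims about $F_N$ and $\Psi$.

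For the last claim, let $h^\sharp$ be the image of $w(\pi,\mu)h(\dd\mu)$ under $\mu\mapsto f=w(\cdot,\mu)/w(\pi,\mu)\in L_1$. The image of the star under this map is a sufficient statistic, and it is Poisson with intensity $d\,f(X_1)h^\sharp(\dd f)$. So it is enough to recover $h^\sharp$. Let $u$ be bounded with $\int u=0$. For small $\theta$, let $\zeta$ give weights $\frac13$ and $\frac23$ to the densities $1+2\theta u$ and $1-\theta u$. For $j\ge2$, the coefficient of $\theta^j$ in $\Phi(h,\zeta)$ is a nonzero multiple of $\int(\int uf)^jh^\sharp(\dd f)$. The moments of order $0$ and $1$ depend only on $|h|$. Thus we know the law under $h^\sharp$ of every continuous linear functional of $f$, and this determines $h^\sharp$.
\end{proof}

For $t\ge0$ define
$$\cB_{t,h}(\nu)=\Psi(h+t\nu)-\tfrac t2\Phi(\nu),\qquad L(t,h)=\max\{\cB_{t,h}(\nu):\nu=T(h+t\nu)\}.$$
Unwinding the definitions gives $t\,\cI(w,td)=\frac t2\Phi(\top)-L(t,0)$, and the maximizers at $(t,0)$ are the optimal channels at degree $td$.

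\begin{lem}\label{subgrad}
The maximum is attained, and $L$ is upper semicontinuous. If $\nu$ attains $L(t,h)$, then for every field $g$ and every $t'\ge0$,
\begin{equation}\label{sub}
L(t,h+g)\ge L(t,h)+\Phi(g,\nu),\qquad L(t',h)\ge L(t,h)+\tfrac{t'-t}2\Phi(\nu).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\nu_0$ and $\nu_1=T(h+t\nu_0)$ are comparable, and let $\nu_u=(1-u)\nu_0+u\nu_1$. Then
$$\frac{\dd}{\dd u}\cB_{t,h}(\nu_u)=t\,\Phi\big(\nu_1-\nu_0,\ T(h+t\nu_u)-\nu_u\big).$$
If $\nu_0\preceq\nu_1$ then $\nu_u\preceq\nu_1\preceq T(h+t\nu_u)$, and in the other case both relations reverse. So the derivative is nonnegative by Lemma \ref{super}. Iterating gives a monotone sequence of channels. It converges to a fixed point, and hence $L(t,h)\ge\cB_{t,h}(\nu_0)$.

Taking $\nu_0=\bot$ shows that fixed points exist, and compactness gives the first assertion. A fixed point at $(t,h)$ is comparable with its image at $(t,h+g)$ and at $(t',h)$. So $L(t,h+g)\ge\cB_{t,h+g}(\nu)$ and $L(t',h)\ge\cB_{t',h}(\nu)$. Now apply \eqref{S1} to $\Psi$.
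\end{proof}

\begin{prop}\label{fixed}
For fixed $w$ and $d$, we have $F_N(1,0)\to L(1,0)$ as $N\to\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{unique}, the limit $F_\infty(h)=\lim_NF_N(1,h)$ exists.

\emph{Lower bound.} Fix $\delta\in(0,1)$. Let $\bar F$ and $\bar\nu$ be the averages of $F_N(t,h+s\top)$ and $\nu_N(t,h+s\top)$ over $s\in[0,\delta]$. Then $\partial_g\bar F=\Phi(g,\bar\nu)$. The channels being averaged are pairwise comparable, so by Lemma \ref{super} the average of their $\Phi$ values is at least $\Phi(\bar\nu)$. Proposition \ref{decouple} therefore gives $2\partial_t\bar F\ge\Phi(\bar\nu)-o(1)$, uniformly for bounded $|h|$. Consider
$$\Theta(t,h)=L(t,h)-\bar F(t,h)-2\delta t-\delta|h|,\qquad t\in[0,1].$$
Both $L$ and $\bar F$ are within $2$ of $\Psi(h)$, so $\Theta$ has a maximum at a point with $|h|\le8/\delta$. Let $\nu$ attain $L$ there. Adding a small multiple of a channel $\zeta$ and using \eqref{sub} shows that $\Phi(\zeta,\nu)\le\Phi(\zeta,\bar\nu)+\delta$. Taking $\zeta=\nu$ and then $\zeta=\bar\nu$, we get $\Phi(\nu)\le\Phi(\bar\nu)+2\delta$. If $t>0$, lowering $t$ and using \eqref{sub} gives
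$$\Phi(\nu)\ge2\partial_t\bar F+4\delta\ge\Phi(\bar\nu)+4\delta-o(1),$$
a contradiction for large $N$. So the maximum is at $t=0$, where $\Theta\le\delta$. Hence $L(1,0)\le F_N(1,0)+4\delta$.

\emph{Upper bound.} Let $(\zeta_i)$ be a dense sequence of channels. The function $F_\infty(\sum_iu_i\zeta_i)$ is convex in each $u_i$. By Fubini's theorem there is $h_0=\sum_iu_i\zeta_i$, with all $u_i>0$ and with arbitrarily small mass, at which every partial derivative $p_i$ exists.

Fix $r$ and $0<\theta<\min_{i\le r}u_i$, and take the ladder generated by $\nu_N$ from $h_0$. Its translate by any $g\in\{0,\pm\theta\zeta_1,\dots,\pm\theta\zeta_r\}$ is again a ladder. Choose $\ell$ for which the error in Lemma \ref{ladder}, summed over these translates, is $O(r/K)+o(1)$, and drop $\ell$ from the notation. Put $D_j=F_N(t_j,h_j+g)-F_N(t_j,h_j)$. Up to those errors,
$$D_{j+1}-D_j=-\tfrac\tau2\Phi\big(\nu_N(t_j,h_j+g)-\nu_j\big)\le0,$$
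because the two channels are comparable. By \eqref{S1}, $\Phi(g,\nu_j)\le D_j$ for either sign of $g$. So for all $j\le m$,
$$\Phi(g,\nu_j)\le F_\infty(h_0+g)-F_\infty(h_0)+O(r/K)+o(1).$$
Let $N\to\infty$, $K\to\infty$, $\theta\to0$ and $r\to\infty$ in this order. Along a diagonal sequence, $\max_j|\Phi(\zeta_i,\nu_j)-p_i|\to0$ for every $i$. By uniform continuity, $\Phi(\zeta,\nu_j-\nu_{j'})\to0$ uniformly in $j$, $j'$ and the channel $\zeta$.

Pass to a subsequence along which $\tau\sum_{j<m}\nu_j$ converges to a channel $\beta$. Then $h_m\to h_0+\beta$, and $\nu_m=T(h_m)$ converges to $\nu=T(h_0+\beta)$. Thus $\Phi(\cdot,\beta)=\Phi(\cdot,\nu)$, and Lemma \ref{cont} gives $\nu=T(h_0+\nu)$. The ladder with $g=0$ gives $\Psi(h_m)-F_N(1,h_0)-\frac\tau2\sum_{j<m}\Phi(\nu_j)\to0$. Therefore $F_\infty(h_0)=\cB_{1,h_0}(\nu)\le L(1,h_0)$. Let $|h_0|\to0$ and use upper semicontinuity.
\end{proof}

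\subsection{Estimators}

\begin{proof}[Proof of Theorem \ref{main}]
(a) For each $n$, Proposition \ref{fixed} provides $N\ge n$ with $|F_N(1,0)-L(1,0)|\le1/n$. Proposition \ref{unique} then gives $F_n(1,0)=L(1,0)+o(1)$.

For $u\le1$, let $E_u$ contain each pair independently with probability $u$, and let $i(u)=I(X;G_{E_u}\mid E_u)$. Define $i(1+\epsilon)$ by revealing all of $G$ and also a fresh copy of each pair with probability $\epsilon$. Replace these observations one at a time by Poisson counts. By Lemma \ref{small}(a), each replacement changes the information by $O(\rho^2)$. The previous paragraph, applied at degree $ud$, now gives
\begin{equation}\label{iu}
i(u)=nd\,\big(\tfrac u2\Phi(\top)-L(u,0)+o(1)\big),\qquad u\in\{1-\epsilon,1,1+\epsilon\}.
\end{equation}
The case $u=1$ is (a).

(b) The posterior mean minimizes the risk. Its risk is $I(X;G'_{12}\mid G)/\rho$, where $G'_{12}$ is a fresh copy of $G_{12}$. Information is subadditive over fresh observations, so $i(1+\epsilon)-i(1)\le\frac12\epsilon nd\inf\cR$. By \eqref{iu} and \eqref{sub}, the left side is at least $\frac12\epsilon nd\,(\cE(\nu_+)-o(1))$.

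For the upper bound, let $P$ be the law of $G$ and let $Q$ be any law with $\KL(P\|Q)=o(nd)$. Let $P_{e,u}$ and $Q_{e,u}$ be their conditional probabilities that $e$ is an edge, given $G$ on $E_u\setminus\{e\}$. Define $\hat H_e$ as the average of $Q_{e,u}$ over $E_u$ and over $u\in[1-\epsilon,1]$. We have $\E\kl(H_e,Q_{e,u})=\E\kl(H_e,P_{e,u})+\E\kl(P_{e,u},Q_{e,u})$, and the chain rule gives
\begin{equation}\label{chain}
\sum_e\E\kl(H_e,P_{e,u})=i'(u),\qquad\int_0^1\sum_e\E\kl(P_{e,u},Q_{e,u})\,\dd u=\KL(P\|Q).
\end{equation}
By convexity of $\kl$, \eqref{iu} and \eqref{sub},
$$\cR(\hat H)\le\frac2{\epsilon nd}\big(i(1)-i(1-\epsilon)+\KL(P\|Q)\big)\le\cE(\nu_-)+o(1).$$
Taking $Q=P$ proves (b).

(c) We need a suitable $Q$ that does not depend on $W$. In the case $d=o(\log n)$, set $k=\lceil n^{1/3}\rceil$. Let the integer $M\to\infty$ so slowly that $k^2\log M=o(nd)$, and in the case $d=o(\log n)$ also $M^2d=o(\log n)$. Under $Q$, choose a uniform symmetric $k\times k$ matrix with entries in the grid $\{1/M,2/M,\dots,1\}$, a uniform vector of block sizes, and a uniform assignment of vertices with those sizes. Then draw edges using $\rho$ times the matrix. Let $w'$ be any $k$-block graphon with values in the grid, and let $P'$ be the law of the $\rho w'$-random graph. Pointwise,
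$$Q\ge M^{-k^2}\tbinom{n+k}k^{-1}P'=\exp(-o(nd))\,P',$$
since $\log\binom{n+k}k\le k+\sqrt{nk}$. So it suffices to find such a $w'$ with $\KL(P\|P')=o(nd)$. Let $\tilde w$ be $w$ rounded up to the grid. Then $\kl(\rho w,\rho\tilde w)=O(\rho/M)$, and if $w$ has $k$ blocks we may take $w'=\tilde w$.

Now suppose that $d=o(\log n)$ and $w$ is arbitrary. Give the vertices independent uniform colors in $\{1,\dots,M\}$. For each color draw a list of $m=\lfloor k/M\rfloor$ independent uniform labels. Define a law $Q_j$ on graphs as follows. Vertices of color at most $j$ draw their labels from their color's list, and the others draw from $\pi$. Pairs of equal color are joined with probability $\rho$, and other pairs according to $\rho\tilde w$. Then $\E\KL(P\|Q_0)=O(nd/M)$.

Given the labels of the other colors, the likelihood factors over the vertices $v$ of color $j$. Let $r_v$ be the average of the factor of $v$ over the $j$th list, divided by its average over $\pi$. Then $Q_j(G)/Q_{j-1}(G)$ is the mean of $\prod_vr_v$ under the $Q_{j-1}$-posterior, and this posterior does not depend on the $j$th list. The largest and smallest values of the factor of $v$ have ratio at most $\Lambda_v=M^{\deg v}\exp(2d)$. Over the choice of the list, $r_v$ thus has mean $1$ and variance at most $\Lambda_v/m$, and $r_v\ge1/\Lambda_v$. Since $\log r\ge(r-1)-(r-1)^2/r$, the mean of $\log r_v$ is at least $-\Lambda_v^2/m$. By Jensen's inequality,
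$$\E\KL(P\|Q_M)\le O(nd/M)+\frac nm\exp(4d+M^2d)=o(nd).$$
Averaging $Q_M$ over the colors does not increase the divergence, and it gives a law $P'$ with $Mm\le k$ blocks. Some choice of the lists then provides $w'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{L2}]
If $\xi\in[0,1]$ and $\hat\xi$ is a conditional expectation of $\xi$, then
$$\tfrac12\E(\xi-\hat\xi)^2\le\E\phi(\xi)-\E\phi(\hat\xi)\le\omega\big(\E(\xi-\hat\xi)^2\big).$$
Let $\hat w=\E[w(X_1,X_2)\mid G]$. The posterior mean is optimal for both losses. Its risk is $\Phi(\top)-\E\phi(\hat w)+O(\rho)$, and its squared error is $V-\rho^2\operatorname{Var}\hat w$. Apply the display to $(\hat w,\E\hat w)$ and to $(w(X_1,X_2),\hat w)$. With Theorem \ref{main}(b), this gives both lower bounds. The same argument with $P_{e,u}/\rho$ in place of $\hat w$ gives the upper bounds for $P_{e,u}$, averaged over $u\in[1-\epsilon,1]$. To pass to $\hat H$, use convexity, \eqref{chain} and
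$$\E(H_e-Q_{e,u})^2\le\E(H_e-P_{e,u})^2+2\rho\,\E\kl(P_{e,u},Q_{e,u}),$$
which holds because both predictions are at most $\rho$. Finally, for a graphon with $k\le n$ blocks, the step function of $H$ has expected squared $\delta_2$ distance $O(\rho^2\sqrt{k/n})$ from $W$ \cite[Proposition 3.2]{KTV}. So the step function of $\hat H$ has the stated $\delta_2$ error.
\end{proof}

\section{Appendix}

Here we prove Proposition \ref{geo}. By Lemma \ref{small}(a), applied one pair at a time, changing $w$ to $w'$ changes $I(X;G)/(nd)$ by at most $\omega(\|w-w'\|_1)+O(\rho)$. The law of $X_1\cdot X_2/\sqrt D$ tends to the standard normal law in total variation. So in computing the limit we may assume that $\kappa$ is smooth, Lipschitz and bounded below by a positive constant. We write $\alpha$ for $d/D$ and put $c(p)=-(p+\log(1-p))/(2\alpha)$.

Realize a label $x$ as $B_1$ for a Brownian motion $B$ in $\mathbb R^D$, and let $\lambda_p$ be the channel that observes $B_p$. These channels increase with $p$, and the central limit theorem gives $\Phi(\lambda_p)\to\gamma(p^2)$. The convergence is uniform by monotonicity. The following lemma solves the problem for one vertex. It is a variant of the formula for generalized linear models \cite{BKMMZ}, and we prove it by adaptive interpolation \cite{BM} and stochastic localization \cite{Eld}.

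\begin{lem}\label{onevertex}
Uniformly over rotation invariant fields $h$ of bounded mass,
$$\Psi(h)=\max_p\{\Phi(h,\lambda_p)-c(p)\}+o(1).$$
\end{lem}

\begin{proof}
Put $\Gamma(p)=\Phi(h,\lambda_p)$ and $f_\mu=w(\cdot,\mu)$. By It\^o's formula,
$$\Gamma'(p)=\frac12\int\E\,\frac{|\E[\nabla f_\mu(x)\mid B_p]|^2}{\E[f_\mu(x)\mid B_p]}\,h(\dd\mu).$$
This is $O(1)$, and it is nondecreasing by Jensen's inequality. After changing $\Gamma$ by $o(1)$, we may assume that it is also smooth.

Observe a $uh$-star and the path $y_r=rx+B'_r$, where $B'$ is a new Brownian motion. Let $m_r$ and $C_r$ be the posterior mean and covariance, let $Z_r$ be the normalizing constant of the posterior, and let $\nu_{u,r}$ be the channel. Put
$$p(u,r)=\frac{\E|m_r|^2}D,\qquad\Lambda(u,r)=u\Phi(h,\top)+\frac r{2\alpha}-\frac{I(x;\text{star},y_r)}d.$$
Then $\partial_u\Lambda=\Phi(h,\nu_{u,r})$, $\partial_r\Lambda=p/(2\alpha)$, $\Lambda(1,0)=\Psi(h)$ and $\Lambda(0,2\alpha v)=\max_p\{vp-c(p)\}$. Fix $\delta\in(0,1)$ and let $\Delta=p(u,r+\delta)-p(u,r)$. We claim that for bounded $r$,
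\begin{equation}\label{scalar}
|\partial_u\Lambda-\Gamma(p(u,r))|\le\omega(\Delta)+o(1).
\end{equation}

First, $\operatorname{Var}\log Z_r=O(D)$. Given $x$, this follows from the Gaussian and Poisson Poincar\'e inequalities, since the gradient in $y_r$ is $m_r$ and one more point changes $\log Z_r$ by $O(1)$. The derivative of $\E[\log Z_r\mid x]$ in any unit direction is at most $r\E[|m_r|\mid x]+O(d/\sqrt D)$, so the Gaussian inequality also controls the dependence on $x$.

Next, with $\bar B$ the innovation Brownian motion, the filtering equations are $\dd m_r=C_r\,\dd\bar B_r$ and $\dd\log Z_r=m_r\cdot\dd\bar B_r+\frac12|m_r|^2\dd r$. The second shows that $\int_r^{r+\delta}|m_s|^2\dd s$ has variance $O(D)$. Since $\E|m_s-m_r|^2\le D\Delta$ on this interval, $|m_r|^2/D$ is within $\omega(\Delta)+o(1)$ of $p$ in mean. The first equation shows that $\int\E\|C_s\|_F^2\,\dd s\le D$. By the law of total covariance, $\E\|C_r\|_F\le\sqrt{D/\delta}+D\Delta$.

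It follows that for $j$ samples from the posterior, each entry of the Gram matrix divided by $D$ is within $\omega(\Delta)+o(1)$ in mean of $1$ on the diagonal and of $p$ off it. The same holds for the channel $\lambda_p$. Both $j$-tuples are rotation invariant, so each is the square root of its Gram matrix applied to an independent uniform orthonormal frame. Using one frame for both couples corresponding samples at mean distance at most $j\sqrt D\,(\omega(\Delta)+o(1))$. We also have $\int|f_\mu(x)-f_\mu(x')|h(\dd\mu)=O(|x-x'|/\sqrt D)$. Replacing posteriors by the empirical measures of their samples costs $\omega(1/j)$. So the left side of \eqref{scalar} is at most $\omega(1/j)+j\omega(\Delta)+o(1)$ for each fixed $j$, which proves the claim.

Let $v(u,r)$ be either a constant $\Gamma'(p_*)$ or the function $\Gamma'(p(u,r))$. Solve $\dot r=-2\alpha v$ backwards from $r(1)=r_0\in[0,\sqrt\delta]$. As $v$ is nondecreasing in $r$, the map $r_0\mapsto r(u)$ does not contract distances. Hence $\Delta$ averages to at most $\sqrt\delta$ over $u$ and $r_0$. Along some trajectory, \eqref{scalar} then gives
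$$\Psi(h)=\max_{p'}\Big\{\int_0^1\big[\Gamma(p)+(p'-p)v\big]\dd u-c(p')\Big\}$$
up to an error $\omega(\delta)+o(1)$. By convexity of $\Gamma$, the first choice of $v$ makes the right side at least $\Gamma(p_*)-c(p_*)$. The second makes it at most $\max_{p'}\{\Gamma(p')-c(p')\}$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geo}]
Work in the cone of rotation invariant fields, which $\nu_n$ preserves. Let
$$F^*(t,h)=\max_p\big\{\Phi(h,\lambda_p)+\tfrac t2\Phi(\lambda_p)-c(p)\big\},$$
and let $\nu^*(t,h)=\lambda_p$ for the largest maximizer $p$. By Lemma \ref{super}, increasing $t$ or $h$ can only favor larger $p$, so $\nu^*$ is increasing. Since $F^*$ is a maximum of affine functions, \eqref{S1} and \eqref{S2} follow, and $(F^*,\nu^*)$ is a solution. Lemma \ref{onevertex} and Proposition \ref{unique} give $F_n(1,0)=F^*(1,0)+o(1)$, which is the stated formula.

For general $\kappa$, the formula at degree $ud$ and Theorem \ref{main}(a) give $L(u,0)\to\max_p\{\frac u2\gamma(p^2)-c(p)\}$. This limit equals $\frac u2\gamma(0)$ when $u\alpha\le\alpha_c$ and is larger otherwise. By \eqref{sub},
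$$\Phi(\nu_+)\le\frac2\epsilon\big(L(1+2\epsilon,0)-L(1+\epsilon,0)\big),\qquad\Phi(\nu_-)\ge\frac{2L(1-\epsilon,0)}{1-\epsilon}.$$
Since $\Phi(\bot)\to\gamma(0)$, Corollary \ref{L2}(a) with a small $\epsilon$ gives the threshold.
\end{proof}

\end{document}
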